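\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Anti-pluricanonical maps of weak $\mathbb Q$-Fano 3-folds]
{Anti-pluricanonical maps of weak $\mathbb Q$-Fano 3-folds:
the bound 21 and its five exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\oX}{{\overline X}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}
\newcommand{\rounddown}[1]{\lfloor{#1}\rfloor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{Prbm}{\bf Problem}
\numberwithin{equation}{section}

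\begin{document}
\begin{abstract}
We prove that the $m$-th anti-canonical map of a canonical weak
$\bQ$-Fano 3-fold is birational for all $m\geq 21$, unless the
anti-canonical model is a weighted hypersurface of one of five types.
Both the bound and the list are sharp.
\end{abstract}
\maketitle

\section{\bf Introduction}

A normal complex projective 3-fold $X$ is a {\it canonical weak
$\bQ$-Fano 3-fold} if its singularities are canonical and $-K_X$ is
nef and big. We write $r_X$ for the Cartier index of $K_X$, $P_{-m}$
for $h^0(X,-mK_X)$, and $\varphi_{-m}$ for the map given by $|-mK_X|$.
The {\it anti-canonical model} is $\oX=\operatorname{Proj}R$, where
$R=\bigoplus_{m\geq0}H^0(X,-mK_X)$.

M. Chen \cite{Ch} asked for the optimal constant from which on
$\varphi_{-m}$ is always birational onto its image. We study a finer
question.

\begin{Prbm}\label{P}
Given a large $m$, for which $X$ does $\varphi_{-m}$ fail to be
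birational?
\end{Prbm}

The bounds in \cite[Theorem 1.1]{Ch} are $32$, $\max\{2r_X+16,48\}$
and (for $r_X\geq4$) $3r_X+10$, according to the dimension of the image
of $\varphi_{-8}$. Chen and Jiang \cite{CJ1} proved birationality for
$m\geq97$ in general, and for $m\geq39$ when $X$ is $\bQ$-factorial
terminal of Picard number one. In \cite{CJ2} they obtained $m\geq52$
on a suitable birational model. The best general bound in the
literature is $m\geq59$, due to Jiang and Zou \cite{JZ}. On the other
side, $\varphi_{-32}$ is not birational for
$X_{66}\subset\bP(1,5,6,22,33)$.

We solve Problem \ref{P} for every $m\geq21$.

\begin{thm}\label{main}
Let $X$ be a canonical weak $\bQ$-Fano 3-fold. Then $\varphi_{-m}$ is
birational for all $m\geq21$, unless $\oX$ is an anti-canonically
embedded hypersurface $w^2=F(x_0,x_1,x_2,x_3)$ of one of the types
\begin{gather*}
X_{44}\subset\bP(1,4,5,13,22),\qquad X_{48}\subset\bP(1,3,5,16,24),\\
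X_{50}\subset\bP(1,7,8,10,25),\qquad X_{54}\subset\bP(1,4,5,18,27),\\
X_{66}\subset\bP(1,5,6,22,33).
\end{gather*}
In these cases $\varphi_{-m}$ is birational exactly for
$m\geq22,24,25,27,33$ respectively.
\end{thm}

\begin{rem}
All five types occur: they are the last five entries of
\cite[List 16.6]{IF}. The number $21$ cannot be lowered, as
$X_{42}\subset\bP(1,1,6,14,21)$ shows. The theorem implies that the
optimal uniform bound is $33$, and that $X_{66}$ is the only type
which needs more than $27$.
\end{rem}

The second main result of \cite{Ch} is the bound $6$ for
``standard'' $\bQ$-Fano 3-folds. These have Picard number one and an
irreducible anti-canonical divisor of non-negative Kodaira dimension.
We show that the condition $P_{-1}\geq3$ alone suffices. We also
sharpen the bounds of \cite{Ch} in terms of the index.

\begin{thm}\label{second}
Let $X$ be a canonical weak $\bQ$-Fano 3-fold. Then $\varphi_{-m}$ is
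birational in each of the following cases:
\begin{itemize}
\item[(i)] $P_{-1}\geq2$ and $m\geq21$;
\item[(ii)] $P_{-1}\geq3$ and $m\geq6$;
\item[(iii)] $r_X\geq2$ and $m\geq3r_X$.
\end{itemize}
\end{thm}

The above $X_{42}$ shows that (i) is optimal. (It also shows that the
genus condition in \cite[Theorem 1.3]{Ch} has to be read as
$P_{-1}\geq3$.) The hypersurface $X_{12}\subset\bP(1,1,1,4,6)$ attains
the bounds in (ii) and (iii).

As in \cite{Ch,CJ2,JZ}, we restrict $|-mK_X|$ to a moving surface $S$
and apply a Reider-type criterion there. Three ingredients account for
the improvement. The first is a lower bound for $K_X^2\cdot S$ which
does not involve $r_X$ (Theorem \ref{empty} and Lemma \ref{nonempty}).
The second is a genus inequality, which shows that the obstruction is
a covering family of elliptic curves of small degree (Theorem
\ref{key}). The third is a bound for $-K_X^3$ in the presence of such a
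family, together with its equality case (Propositions \ref{vol} and
\ref{equality}). Nine baskets escape this argument, and for them we
find a system of parameters of $R$. For $\bQ$-factorial terminal $X$
of Picard number one, the types $X_{48}$, $X_{54}$ and $X_{66}$ were
already characterized by their numerical data by Jiang \cite{J}.
Problem \ref{P} is left open for $m\leq20$.

Section 2 studies the surface $S$, and Section 3 contains the key
theorem and the results on elliptic curves. Theorems \ref{main} and
\ref{second} are proved in Section 4. The Appendix lists the baskets of
small volume by the method of J. A. Chen and M. Chen \cite{CC}.

\section{\bf Preliminaries and the main reduction}

\begin{setup}{\bf Convention.}
A crepant $\bQ$-factorial terminalization changes neither $R$ nor
$r_X$, so from now on $X$ is $\bQ$-factorial and terminal. Put
$A=-K_X$ and $v=A^3$, and let $\psi:X\to\oX$ be the natural morphism.
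By vanishing and duality, $R$ is a normal Gorenstein domain with
$\omega_R=R(-1)$.

Let $m_0$ be the least positive integer with $P_{-m_0}\geq2$. We use
the following known facts: $m_0\leq8$ \cite[Theorem 1.1]{CC}, and
$P_{-k}>0$ for all $k\geq6$ \cite[Corollary 5.1]{Ch}.
\end{setup}

\begin{setup}{\bf Riemann--Roch.}
Let $B=\{(b_i,r_i)\}$ be Reid's basket \cite{YPG}. Here $(b,r)$, with
$0<b\leq r/2$, stands for a point of type $\frac1r(1,-1,b)$. If a Weil
divisor $D$ is locally equivalent to $lK_X$ at the $i$-th point, let
$s_i(D)\in[0,r_i)$ be the residue $\overline{lb_i}$ modulo $r_i$.
Adding Reid's formulae \cite[10.2]{YPG} for $D$ and $-D$ gives
\begin{equation}\label{RR}
\chi(D)+\chi(-D)=2+\frac12A\cdot D^2-
\sum_i\frac{s_i(D)(r_i-s_i(D))}{2r_i}.
\end{equation}
This holds on any projective $\bQ$-factorial terminal 3-fold with
$\chi(\OO)=1$. Polarizing it, we get
\begin{equation}\label{cong}
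A\cdot D\cdot D'\equiv-\sum_i\frac{s_i(D)s_i(D')}{r_i}\pmod{\bZ}.
\end{equation}
For $D=kA$ with $k\geq1$, vanishing and duality turn \eqref{RR} into
\begin{equation}\label{Q}
Q_k:=P_{-k}-P_{-(k-1)}=2+\frac{k^2v}2-
\sum_i\frac{\overline{kb_i}(r_i-\overline{kb_i})}{2r_i}.
\end{equation}
Finally, by \cite{KMMT} and \cite[10.3]{YPG},
\begin{equation}\label{24}
\sum_i\Big(r_i-\frac1{r_i}\Big)\leq24.
\end{equation}
\end{setup}

\begin{setup}\label{set}{\bf The surface $S$.}
If $|m_0A|$ is composed with a pencil, take the underlying irreducible
pencil, which is rational since $h^1(\OO_X)=0$. Otherwise take a
general pencil in the movable part of $|m_0A|$. Let $S$ be a general
member of the chosen pencil. It is a prime divisor, and
$|m_0A-S|\neq\emptyset$. Define
$$\delta=A^2\cdot S>0,\qquad \gamma=A\cdot S^2\geq0,\qquad
\tau=\delta/v\leq m_0.$$
Call $\mu\in\bQ$ {\it admissible} if $\mu A-S$ is $\bQ$-linearly
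equivalent to an effective $\bQ$-divisor. For example, $m_0$ is
admissible.

Let $\pi:Y\to X$ be a log resolution on which the pencil becomes a
fibration $Y\to\bP^1$, and let $S_Y$ be the fiber over $S$. Write
$$K_Y=\pi^*K_X+E_\pi,\qquad \pi^*S=S_Y+G,\qquad L=\pi^*A|_{S_Y}.$$
Then $L$ is nef and $L^2=\delta$.
\end{setup}

\begin{lem}\label{lattice}
Let $\varrho$ be the least common multiple of $r_X$ and all $r_ir_j$
with $i\neq j$. Then $v,\delta,\gamma\in\frac1{r_X}\bZ$, and
$\delta^2-v\gamma$ is a non-negative element of $\frac1\varrho\bZ$. If
$\delta^2=v\gamma$, then $\tau$ is admissible and $\tau^2r_Xv\in\bZ$.
\end{lem}
\begin{proof}
By \eqref{cong}, the matrix
$\left(\begin{smallmatrix}v&\delta\\ \delta&\gamma\end{smallmatrix}\right)$
is an integral matrix plus $\sum M_i/r_i$, where each $M_i$ is integral
of rank at most one. Expanding the determinant gives the integrality
statements.

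Let $H=\psi^*\overline H$ be a general member of a large free system
$|kA|$. It is smooth and $h^1(\OO_H)=0$. The Hodge index theorem on
$H$ gives $\delta^2\geq v\gamma$. If equality holds, then
$(S-\tau A)|_H\sim_\bQ0$. The restriction
$\operatorname{Cl}(\oX)\to\operatorname{Cl}(\overline H)$ is injective
by \cite[Theorem 1]{RS}. Hence $\psi_*S\sim_\bQ-\tau K_\oX$, and
$\tau A\sim_\bQ\psi^*\psi_*S\geq S$. Moreover $\tau^2r_Xv=r_X\gamma$.
\end{proof}

The use of Riemann--Roch for components of anti-canonical systems goes
back to Alexeev \cite{Al}, and the use of the MMP to study pencils to
\cite{CJ2,JZ}. The next proof combines the two.

\begin{thm}\label{empty}
If $|K_X+S|=\emptyset$, then $\gamma\geq\frac12$ or
$\gamma+\delta\geq1$. In particular $\delta\geq\frac1{2m_0}$.
\end{thm}
\begin{proof}
The last assertion follows from the first because
$m_0\delta\geq\gamma$. Assume $\gamma<\frac12$.
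\smallskip

{\bf Step 1.} {\it Making $S$ nef.}
Since $X$ is of Fano type, it is a Mori dream space \cite{BCHM}. First
run an $S$-MMP over $\oX$. As $S$ is movable, this consists of flops,
and afterwards $S+\lambda A$ is nef for $\lambda\gg0$. Then run the
$S$-MMP with scaling of $A$. Each of its rays is $S$-negative and
$(S+\lambda A)$-trivial for some $\lambda>0$, so each step is a
$K$-flip. We reach a $\bQ$-factorial terminal 3-fold $X'$ of Fano
type, isomorphic to $X$ in codimension one. On it $S'$ is semiample,
and $S'+\lambda A'$ is nef for some $\lambda>0$.

We may assume that $q:Y\to X'$ is a morphism. By the negativity lemma,
$\pi^*S-q^*S'$ is effective and exceptional. Therefore
$$\gamma=\pi^*A\cdot\pi^*S\cdot q^*S'\geq\pi^*A\cdot(q^*S')^2
=A'\cdot S'^2.$$

{\bf Step 2.} {\it $S'$ defines a del Pezzo fibration.}
Vanishing gives $\chi(S')=h^0(S')\geq2$. We have
$h^0(-S')=h^1(-S')=0$ since $S'$ is a prime divisor, and
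$h^3(-S')=h^0(K_{X'}+S')=0$. So $\chi(-S')\geq0$. By \eqref{RR} on
$X'$,
$$A'\cdot S'^2-\sum_i\frac{s_i(S')(r_i-s_i(S'))}{r_i}$$
is a non-negative even integer. A non-zero term of the sum is at least
$\frac12$, so $A'\cdot S'^2=0$. Since $A'$ is big, $S'$ is a general
fiber of a morphism $X'\to\bP^1$. It is smooth and
$-K_{S'}=A'|_{S'}$ is nef and big. Thus $K_{S'}^2\geq1$.
\smallskip

{\bf Step 3.} {\it A computation on $S_Y$.}
Factor $\sigma:S_Y\to S'$ into blow-ups of points $p_j$, and let $E_j$
be the total transforms of the exceptional curves. The divisor
$N=E_\pi|_{S_Y}\equiv K_{S_Y}+L$ is effective, and its support is the
exceptional locus of $\sigma$. So we can write
$$N=\sum(1-c_j)E_j,\qquad L\equiv-\sigma^*K_{S'}-\sum c_jE_j.$$
Let $\Gamma_k$ be the strict transform of the $k$-th exceptional
curve, and write $j\to k$ if $p_j$ is proximate to $p_k$. Then
\begin{equation}\label{prox}
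L\cdot\Gamma_k=c_k-\sum_{j\to k}c_j\geq0.
\end{equation}
We have $c_j<1$ when $p_j$ lies on $S'$, so $0\leq c_j<1$ for all $j$.
For $H$ as in the previous proof, the genus of $\pi^*H\cap S_Y$ is at
most the arithmetic genus of $H\cap S$. By adjunction this says
$K_{S_Y}\cdot L\leq\gamma-\delta$. Hence
$$\gamma\geq N\cdot L=\sum c_j(1-c_j),\qquad \delta\geq1-\sum c_j^2.$$
If all $c_j\leq\frac12$, we get $\gamma+\delta\geq1$, as required.

Otherwise choose $k$ with $c_k>\frac12$ such that $c_j\leq\frac12$ for
all points $p_j$ above $p_k$. If $L\cdot\Gamma_k=0$, then \eqref{prox}
gives $\gamma\geq c_k(1-c_k)+\frac12c_k\geq\frac12$, a contradiction.
So $L\cdot\Gamma_k>0$, and the exceptional divisor containing
$\Gamma_k$ maps onto a curve in $X$. As $X$ is smooth in codimension
two, $\Gamma_k$ has coefficient at least $1$ in $N$. Let $I$ index
$p_k$ and the points below it. For $i\in I$ we have $c_i>\frac12$, so
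by \eqref{prox} none of these $p_i$ is proximate to two points. The
coefficient of $\Gamma_k$ is therefore $\sum_{i\in I}(1-c_i)$. This
gives $\gamma\geq\sum_{i\in I}c_i(1-c_i)>\frac12$, again a
contradiction.
\end{proof}

\begin{lem}\label{nonempty}
If $|K_X+S|\neq\emptyset$, then $\gamma\geq\delta\geq v$, and some
$\mu<3\tau-1$ is admissible. If moreover $P_{-1}\leq1$, then $\tau>1$.
\end{lem}
\begin{proof}
Write $S\sim A+D$ with $D\geq0$. Intersecting with $A\cdot S$ and with
$A^2$ gives the inequalities. If $\tau=1$, then $D$ is
$\psi$-exceptional, so $\psi_*S\sim-K_\oX$ and $P_{-1}\geq2$.

Since $kA-jS\sim(k-j)A-jD$ and $S\not\subset D$, for $0\leq j<k$ we
have
$$h^0(kA-jS)-h^0(kA-(j+1)S)\leq h^0(S_Y,\rounddown{(k-j)L}).$$
The right side is $\frac12\delta(k-j)^2+O(k)$. Summing over $j<tk$, we
find
$$\operatorname{vol}(A-tS)\geq v\big(1-\tau(3t-3t^2+t^3)\big).$$
For $t=1/(3\tau-1)$ this bound equals $vt^2(2-t)/3>0$. So
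$(3\tau-1)A-S$ is big.
\end{proof}

\begin{lem}\label{prime}
Suppose $P_{-1}=1$ and $v=1/r_X$. Then a non-zero $x_0\in R_1$
generates a prime ideal, and $\delta=m_0v$.
\end{lem}
\begin{proof}
By \eqref{cong}, every prime divisor on $\oX$ has degree at least
$1/r_X$. So the divisor $T$ of $x_0$ on $\oX$ is prime. It is not a
fixed component of $|m_0T|$, by the minimality of $m_0$. If $|m_0T|$
is composed with a pencil, then some member of that pencil is $iT$,
and again $i=m_0$ by minimality. In all cases $\psi_*S\sim m_0T$.
\end{proof}

\section{\bf The key theorem}

We need the following Reider-type criterion, which was applied to this
problem in \cite{JZ}.

\begin{lem}[{\cite[Theorem 2.8]{CCCJ}, see also \cite[Section 3]{JZ}}]
\label{reider}
Let $M$ be a nef and big $\bQ$-divisor on a smooth projective surface
$V$. Suppose that $M^2>\beta\geq8$, and that
$M\cdot C\geq4/(1+\sqrt{1-8/\beta})$ for all irreducible curves $C$
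through very general points. Then $|K_V+\roundup M|$ gives a
birational map.
\end{lem}

For an admissible $\mu$ and a real number $\xi>0$, put
$$h(\xi)=\mu+\frac\xi\delta+\frac2\xi.$$
The genus inequality below is an analogue of
\cite[Proposition 5.7]{CJ1} which needs no second linear system.

\begin{thm}\label{key}
Let $0<\xi\leq1$. Assume that $h(\xi)<m+1$, that $P_{-(m-m_0)}>0$, and
that $\varphi_{-m}$ is not birational. Then a general fiber $S_Y$ is
covered by irreducible curves $C$ whose degree $\zeta=L\cdot C$
satisfies
$$0<\zeta<\xi,\qquad 1\leq2p_a(C)-1\leq\mu\zeta+\zeta^2/\delta.$$
If $(m+1)\xi\leq5$, these curves are the fibers of an elliptic
fibration on $S_Y$.
\end{thm}
\begin{proof}
{\bf Step 1.} {\it Curves of small degree.}
Write $\mu\pi^*A\sim_\bQ S_Y+F$ with $F\geq0$. We may assume that $F$
and the exceptional locus have simple normal crossing support. Put
$t=m+1-\mu$ and $M=((m+1)\pi^*A-F)|_{S_Y}\equiv tL$. By
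Kawamata--Viehweg vanishing, the map
$$H^0(Y,K_Y+\roundup{(m+1)\pi^*A-F})\longrightarrow
H^0(S_Y,K_{S_Y}+\roundup M)$$
is surjective. Its source is a subspace of $H^0(X,mA)$. Since
$|mA-S|\neq\emptyset$, the map $\varphi_{-m}$ separates general members
of the pencil. Hence $|K_{S_Y}+\roundup M|$ is not birational.

Apply Lemma \ref{reider} with $\beta=t'^2\delta\geq8$, where
$t'=\xi/\delta+2/\xi<t$. The degree bound there equals
$t'\min\{\xi,2\delta/\xi\}$. We obtain a covering family of curves
with $0<\zeta<\xi$. Let $C$ be a general member. Then $C^2\geq0$, and
$K_{S_Y}\cdot C=E_\pi\cdot C-\zeta>-1$, so $K_{S_Y}\cdot C\geq0$. Thus
$p_a(C)\geq1$, with equality only if $C^2=K_{S_Y}\cdot C=0$.
\smallskip

{\bf Step 2.} {\it The genus.}
Let $\Theta\geq0$ be the combination of the $\pi$-contracted curves on
$S_Y$ for which $C+\Theta$ is orthogonal to all of them. Put
$Z=\rounddown{G|_{S_Y}+\Theta}$. Both $S_Y+G$ and $G|_{S_Y}+\Theta+C$
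are numerically trivial over $X$, so relative vanishing gives
$$R^1\pi_*\OO_Y(K_Y-\rounddown G-S_Y)=0,\qquad
R^1\pi_*\OO_{S_Y}(K_Y-Z-C)=0.$$
Consequently, over an affine open subset of $X$, every section of
$\OO_C(K_Y-Z)\subset\OO_C(K_Y)$ lifts to a section of $\omega_Y$. Every
such 3-form vanishes along $\roundup{E_\pi}$. Since $C\to X$ is finite,
these sections generate $\OO_C(K_Y-Z)$. It follows that
$$Z\cdot C\geq\roundup{E_\pi}\cdot C\geq K_Y\cdot C+\zeta.$$
As $Z\cdot C$ is an integer, $(G|_{S_Y}+\Theta)\cdot C\geq
K_{S_Y}\cdot C+1$. Therefore
$$2p_a(C)-1\leq G\cdot C+(C+\Theta)^2.$$
Here $G\cdot C=\pi^*S\cdot C\leq\mu\zeta$, and
$(C+\Theta)^2\leq\zeta^2/\delta$ by the Hodge index theorem. This
proves the inequality. Finally
$\mu\zeta+\zeta^2/\delta<\xi h(\xi)-2<(m+1)\xi-2$, which gives the last
assertion.
\end{proof}

\begin{setup}\label{ell}{\bf Elliptic curves of small degree.}
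In the rest of this section, suppose that a general $S_Y$ has an
elliptic fibration whose general fiber $C$ has degree $\zeta<\frac14$.
Then $\OO_C(K_Y)$ is trivial and
$$\zeta=\sum_Ea(E)\,E\cdot C,$$
where $E$ runs over the $\pi$-exceptional prime divisors meeting $C$,
and $a(E)$ is the discrepancy. We keep infinitely many fibers $S_Y$ for
which the numbers $E\cdot C$ are the same. The curves $C$ on them are
Zariski dense in $Y$.

Each such $E$ lies over a point $o$ of index $r\geq5$, and $a(E)=j/r$
with $0<j<r$. By Mori's classification \cite{Mori,YPG}, the germ at $o$
is
$$\{xy=f(z^r,u)\}\subset\bC^4/\tfrac1r(1,-1,b,0).$$
It contributes copies of $(b,r)$ to $B$. If it contributes only one,
it is the cyclic quotient $\frac1r(1,-1,b)$. Local sections of $kA$ are
the semi-invariants with the same character as $z^k$. Define $s$ by
$1\leq s\leq r/2$ and $sb\equiv\pm j\pmod r$, and put
$$\beta(E)=\frac{j^2}{rs(r-s)}.$$
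\end{setup}

\begin{prop}\label{vol}
We have $v\leq\sum_E\beta(E)\leq\zeta^2/(1-\zeta)$.
\end{prop}
\begin{proof}
A local section of $kA$ has order $\equiv ka(E)\pmod\bZ$ along $E$.
So, after interchanging $x$ and $y$ if necessary, the orders of
$x,y,z,u$ are at least $\frac sr,\frac{r-s}r,\frac jr,1$. Use these
numbers as weights. A local section of $kA$ is a series in monomials
of the right character which are not divisible by $xy$. The number of
such monomials of weight at most $kj/r$ is
$$\frac1r\cdot\frac{(kj)^3}{6jr}\Big(\frac1s+\frac1{r-s}\Big)+O(k^2)
=\beta(E)\frac{k^3}6+O(k^2).$$
Thus if $v>\sum\beta(E)$, then for $k\gg0$ some $D\in|kA|$ has
$\ord_E\pi^*D>ka(E)$ for all $E$. For $C\not\subset\pi^*D$ this gives
$k\zeta=\pi^*D\cdot C>k\zeta$, which is absurd. The second inequality
follows from $s(r-s)/r\geq1-\frac1r\geq1-\zeta$ and
$\sum a(E)\leq\zeta$.
\end{proof}

\begin{prop}\label{equality}
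Suppose that there is only one $E$, that $o$ is a cyclic quotient
point, and that $\zeta=1/r$. If $v=\beta(E)$, then $m_0\leq s$.
\end{prop}
\begin{proof}
Here $a(E)=1/r$ and $E\cdot C=1$. A divisor of discrepancy less than
one appears on every resolution, so $E$ is toric. It is the divisor of
the weighted blow-up with weights $\frac1r(s,r-s,1)$. Grade
$\mathcal P=\bC[x,y,z]$ by $(s,r-s,1)$ and put
$p_k=\dim\mathcal P_k$.

Let $D\in|kA|$ have order $\frac kr-i$ along $E$, where $i\in\bZ$, and
let $D_Y$ be its strict transform. The curves $C$ on a given $S_Y$ are
disjoint, so the points $C\cap E$ are dense in $E$. Choose $C$ with
$C\cap E\notin D_Y$. Since $\OO_C(K_Y)$ is trivial,
$D_Y|_C\sim i(C\cap E)$. Hence $i\geq0$, and $i\neq1$ because $C$ is
elliptic.

Let $R'\subset R$ be the graded subring of sections with $i=0$. Taking
initial forms at $o$ embeds $R'$ in $\mathcal P$ and gives
$$P_{-k}\leq\dim R'_k+\sum_{i\geq2}p_{k-ir}.$$
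The generating function of $p_k+\sum_{i\geq2}p_{k-ir}$ is
$$\frac{1-t^{6r}}{(1-t)(1-t^s)(1-t^{r-s})(1-t^{2r})(1-t^{3r})}.$$
Its coefficients are $\beta(E)(k^3/6+k^2/4)+O(k)$, while
$P_{-k}=v(k^3/6+k^2/4)+O(k)$. So $R'_k$ has codimension $O(k)$ in
$\mathcal P_k$.

In particular every $g\in\mathcal P_l$ is a quotient of homogeneous
elements of $R'$, and so defines a rational section $\tilde g$ of $lA$.
We claim that $\tilde g$ is regular. Let $W\subset X$ be a prime
divisor. The restriction $\nu$ of $\ord_W$ to the function field of
$\operatorname{Proj}\mathcal P$ is trivial or divisorial, and there is a
constant $\lambda$ with
$$\ord_W\tilde g=\nu(\operatorname{div}g)+\lambda\deg g$$
for all homogeneous $g\neq0$. Suppose $\lambda<0$. Then
$\nu(\operatorname{div}g)\geq|\lambda|k$ for all $g\in R'_k$. By Izumi's
inequality, all these $g$ vanish to order at least $ck$ at a fixed
point of the surface $\operatorname{Proj}\mathcal P$, for some $c>0$.
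For large divisible $k$ this imposes at least $c'k^2$ conditions with
$c'>0$, a contradiction. So $\lambda\geq0$, which proves the claim.
Hence $P_{-s}\geq p_s\geq2$.
\end{proof}

\section{\bf Applications}

\begin{proof}[Proof of Theorem \ref{second} (ii) and (iii)]
(ii) By \eqref{Q} we have $v=2P_{-1}-6+\sum b_i(r_i-b_i)/r_i$, so
$v\geq\frac12$. Theorem \ref{empty} and Lemma \ref{nonempty} give
$\delta\geq\frac12$. Take $\mu=1$ and $\xi=\frac12$. Then
$h(\xi)\leq6$, and $\mu\zeta+\zeta^2/\delta<1$ for $\zeta<\xi$. So
$\varphi_{-m}$ is birational by Theorem \ref{key}.

(iii) Put $r=r_X$. Summing \eqref{Q} over $1\leq k\leq r$ and using
\eqref{24} gives $P_{-r}>1$, so $m_0\leq r$. Also $P_{-k}>0$ for
$k\geq2r$; when $r=2$ this follows from $Q_k\geq k^2/4-2$. Since
$\zeta\in\frac1r\bZ$, by Theorem \ref{key} it suffices to have
$h(\frac1r)<3r+1$, that is, $\mu+\frac1{r\delta}<r+1$.

This holds for $\mu=m_0$ unless $m_0=r$ and $\delta=\frac1r\leq v$. In
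that case $|K_X+S|=\emptyset$ by Lemma \ref{nonempty}, and
$\gamma\leq\delta^2/v\leq\delta\leq\frac12$. Theorem \ref{empty} forces
$\gamma=\delta=v$, so $\mu=1$ is admissible by Lemma \ref{lattice}.
\end{proof}

We turn to Theorem \ref{main}, following the cases of Proposition
\ref{list} in the Appendix.

\begin{thm}\label{generic}
If $X$ does not belong to Table 1, then $\varphi_{-m}$ is birational
for all $m\geq21$.
\end{thm}
\begin{proof}
Take $\xi=\frac17$ in cases (a) and (b) of Proposition \ref{list},
$\xi=\frac15$ in case (c), and the listed $\xi$ in Tables 2 and 3.
\smallskip

{\bf Step 1.} {\it We have $h(\xi)<22$ for some admissible $\mu$.}
In Table 2, $\delta=m_0v$ by Lemma \ref{prime}, and $\mu=m_0$ works in
every row. Consider the other cases. If $|K_X+S|=\emptyset$, then
$\mu=m_0$ and Theorem \ref{empty} give $h(\xi)\leq m_0(1+2\xi)+2/\xi$.
This is less than $22$ when $m_0\leq6$ and
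$\frac17\leq\xi\leq\frac15$, and when $m_0\leq8$ and
$\frac2{11}\leq\xi\leq\frac15$. So we may assume that Lemma
\ref{nonempty} applies.

In cases (a), (b), (c) put $d=5,6,8$ respectively. Then $m_0\leq d$ and
$\xi/v\leq6,\frac{14}3,\frac{42}5$ respectively. The convex function
$$\tau\longmapsto3\tau-1+\frac{\xi}{\tau v}+\frac2\xi$$
is at most $22$ at $\tau=1$ and at $\tau=\frac{d+1}3$. So we can take
$\mu<3\tau-1$ if $\tau\leq\frac{d+1}3$, and $\mu=m_0$ otherwise.

There remains Table 3. Suppose first that $\delta^2=v\gamma$, and take
$\mu=\tau\in(1,m_0]$ by Lemma \ref{lattice}. The integer $r_Xv$ is
square-free, so that $\tau\geq2$, except when $v=\frac4{231}$, where
$\tau\geq\frac32$. In every row the convex function
$\tau+\xi/(\tau v)+2/\xi$ is less than $22$ at both ends of this range.

Now suppose $\delta^2>v\gamma$. Since $\gamma\geq\delta$, Lemma
\ref{lattice} gives $\delta(\delta-v)\geq1/\varrho$. The choice
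$\mu=m_0$ works as soon as
$$\delta>\delta_0:=\frac\xi{22-m_0-2/\xi}.$$
This holds in all rows but the last two, because there
$\delta_0(\delta_0-v)<1/\varrho$. In the last row but one we get
$\delta\geq\delta_0$. If equality holds, then $\tau=3$, and Lemma
\ref{nonempty} supplies $\mu<8$, which suffices. In the last row,
suppose $\delta=k/66$ with $k\leq4$, and write $\gamma=l/66$. Then
$k\leq l<k^2$ and $11\mid k^2-l$, so $(k,l)=(4,5)$. But by \eqref{cong}
the points of index $2$ contribute equally to $\gamma$ and $\delta$
modulo $\bZ$. So $33(\gamma-\delta)\in\bZ$, a contradiction.
\smallskip

{\bf Step 2.} {\it Excluding the elliptic curves.}
Suppose that $\varphi_{-m}$ is not birational for some $m\geq21$. The
curves given by Theorem \ref{key} satisfy
$\mu\zeta+\zeta^2/\delta<22\xi-2<3$, so they have $p_a(C)=1$. We are
then in the situation of \ref{ell}, with $\zeta<\xi$.

In cases (a) and (b), Proposition \ref{vol} gives $v<\frac1{42}$, a
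contradiction. In case (c) there are three possibilities: one divisor
$E$ with $j=1$; one with $a(E)=\frac2{11}$; or two with discrepancies in
$\{\frac1{10},\frac1{11}\}$. They give $v\leq\frac1{70}$,
$v\leq\frac2{99}$ and $v\leq\frac1{45}$ respectively, again a
contradiction.

In every row of Tables 2 and 3 we have $\xi\leq2/\max r_i$. So there is
a single $E$, and $\zeta=a(E)=1/r$ with $r>1/\xi$. If $r\geq8$ and
$b\geq2$, then $\beta(E)\leq\frac1{120}$. The other points which can
occur are the following.
$$\begin{array}{c|ccccc}
(b,r)&(2,7)&(3,7)&(1,8)&(1,9)&(1,10)\\ \hline
1/\beta(E)&84&70&56&72&90
\end{array}$$
Comparing with the tables, we find $v>\beta(E)$, contrary to
Proposition \ref{vol}, except at the five underlined points, where
$v=\beta(E)$. Each of these is the only point of its index in $B$, and
so is a cyclic quotient point. Each has $s\leq3<m_0$, contrary to
Proposition \ref{equality}.
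\end{proof}

\begin{prop}\label{hsop}
If $X$ belongs to Table 1, then $R$ has a homogeneous system of
parameters $x_0,x_1,x_2,x_3$ of degrees $1,m_0,m_1,m_2$.
\end{prop}
\begin{proof}
In Table 1 every $r_i$ is a prime power. By \eqref{Q}, $P_{-m_0}=2$ and
$Q_k>Q_{k-m_0}$ for $k=m_1,m_2$. Take $x_0$ as in Lemma \ref{prime} and
$x_1\in R_{m_0}\setminus x_0R$. Then $\mathcal C=R/(x_0,x_1)$ is a
two-dimensional Gorenstein ring with
$\omega_{\mathcal C}=\mathcal C(m_0)$, and $\mathcal C_k=0$ for
$0<k\leq m_0$. We can choose $x_2\in R_{m_1}$ and $x_3\in R_{m_2}$ with
non-zero images in $\mathcal C$.
\smallskip

{\bf Step 1.} {\it $\mathcal C$ is a domain.}
Suppose not. The cycle of $\operatorname{Proj}\mathcal C$ has degree
$m_0/r_X$ and has at least two components, counted with multiplicity.
Let $\Gamma$ be one of them, with ideal
$\mathfrak p\subset\mathcal C$ and degree $d=l/r_X$, where $l\in\bZ$.

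As $\oX$ is Gorenstein in codimension two, the sheaf $\mathcal L_k$
associated with $(\mathcal C/\mathfrak p)(k)$ is
$\OO_\oX(-kK_\oX)|_\Gamma$ modulo torsion. By duality,
$H^1(\Gamma,\mathcal L_k)$ is dual to
$(\operatorname{Ann}\mathfrak p)_{m_0-k}$, which is zero for all
$k\geq0$. Hence $\Gamma\cong\bP^1$ and $\deg\mathcal L_k\geq-1$.

The fiber of $\psi$ over the generic point of $\Gamma$ is a point or,
geometrically, a tree of rational curves. So by Tsen's theorem we can
lift $\Gamma$ isomorphically to $X$. For $o\in\Gamma$ let $w_o(k)$ be
the least local intersection number of $\Gamma$ with an effective
divisor locally equivalent to $kA$. Its denominator divides the index
of $o$, and $w_o(k)\equiv kw_o(1)\pmod\bZ$. The sheaf
$\OO_X(kA)|_\Gamma$ modulo torsion contains $\mathcal L_k$ and has
degree $kd-\sum_ow_o(k)$. Thus for all $k\geq0$,
\begin{equation}\label{w}
\sum_ow_o(k)\equiv kd\pmod\bZ,\qquad\sum_ow_o(k)\leq1+kd.
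\end{equation}
Let $W_p(k)$ be the part of the sum coming from points of $p$-power
index. The congruence determines each $W_p(k)$ modulo $\bZ$.

Suppose that $1/d=q_1\cdots q_t$, where the $q_i$ are coprime prime
powers with $\sum1/q_i<t-2$. Choose $k$ with $kd=t-2-\sum1/q_i$. Then
$\sum_pW_p(k)\geq\sum(1-1/q_i)=2+kd$, contrary to \eqref{w}. This
excludes $l=1$ in all rows, $l=2$ unless $r_X=130$, $l=4$ if $m_0=7$,
and $l=3$ if $m_0=8$. Since the numbers $l$ add up to $m_0$, three
cases remain.

$\bullet$ $r_X=130$ and $d=\frac1{65}$. As $1+d=\frac25+\frac8{13}$, we
get $w_o(1)=\frac8{13}$ at the point $o=\frac1{13}(1,-1,3)$. The orders
of its coordinates along $\Gamma$ are infinite or congruent to
$\frac7{13},\frac6{13},\frac8{13}$. No monomial has order $\frac3{13}$,
so $w_o(2)\geq\frac{16}{13}>1+2d$.

$\bullet$ $m_0=8$ and $d=\frac1{45}$. As $1+d=\frac45+\frac29$, we get
$w_o(1)=\frac29$ at $o=\frac19(1,-1,1)$. The residues for the
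coordinates are $\frac29,\frac79,\frac29$. No monomial has order
$\frac39$, so $w_o(6)\geq\frac{12}9>1+6d$.

$\bullet$ $m_0=6$ and $d=\frac1{40}$. As $1+d=\frac25+\frac58$, we get
$W_2(1)=\frac58$. Let $o=\frac18(1,-1,1)$. If $w_o(1)=\frac58$, the
residues are $\frac58,\frac38,\frac58$, and
$w_o(2)\geq\frac{10}8>1+2d$. Otherwise $w_o(1)=\frac18$, and a point of
index two contributes $\frac12$. Then
$\sum w_o(7)\geq\frac78+\frac12+\frac45>1+7d$.

Each case contradicts \eqref{w}.
\smallskip

{\bf Step 2.} {\it $x_2$ and $x_3$ have no common zero on
$\operatorname{Proj}\mathcal C$.}
Lift the normalization of this integral curve to $X$. On it, $x_2$ and
$x_3$ cut out effective $\bQ$-divisors of degrees $m_0m_1v<1$ and
$m_0m_2v<1$. In every row, the denominator of $m_0m_1v$ is a power of a
prime $p$, and every $r_i$ which is a power of $p$ divides $m_2$. The
part of $\operatorname{div}x_2$ over points of index prime to $p$ has
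integral degree, so it is zero. At the other points $m_2A$ is Cartier,
so $x_3$ has integral order there, and this order must be zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Theorem \ref{second} (i)]
By Theorem \ref{generic} we may assume that $X$ belongs to Table 1. By
Proposition \ref{hsop}, $R$ is a free module of rank $n=m_0m_1m_2v$
over $\bC[x_0,\dots,x_3]$. Since $\omega_R=R(-1)$, the degrees of a
homogeneous basis are symmetric under $k\mapsto e-k$, where
$e=m_0+m_1+m_2$.

In the first six rows $n=2$. After completing the square,
$$R=\bC[x_0,\dots,x_3,w]/(w^2-F),\qquad\deg w=e.$$
So $\varphi_{-m}$ is birational if and only if $m\geq e$. The first
five rows are the exceptions in Theorem \ref{main}, and the sixth has
$e=20$.

In the last three rows $n\geq3$. A basis element of positive degree has
degree at least $m_0$. By symmetry, $n-1$ basis elements have degree at
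most $m_1+m_2\leq19$. So for $m\geq19$ the function field of the image
of $\varphi_{-m}$ has degree at least $n-1>n/2$ over that of
$\bP(1,m_0,m_1,m_2)$. It therefore equals $\bC(X)$.

This proves Theorem \ref{main}. All five exceptions have $P_{-1}=1$,
which gives Theorem \ref{second} (i).
\end{proof}

\section{\bf Appendix: Baskets of small volume}

In a basket we abbreviate $(1,r)$ to $r$, and an exponent denotes
repetition. For instance, $2^3,(3,7),5$ means
$\{3\times(1,2),(3,7),(1,5)\}$.

\begin{prop}\label{list}
One of the following holds:
\begin{itemize}
\item[(a)] $m_0\leq5$ and $v\geq\frac1{42}$;
\item[(b)] $m_0=6$ and $v\geq\frac3{98}$;
\item[(c)] $m_0\in\{7,8\}$, $v\geq\frac1{42}$, and every point of $B$
of index at least $6$ is one of $(2,7),(3,7),(3,8),9,10,11$;
\item[(d)] $(P_{-1},B)$ appears in Table 1, 2 or 3.
\end{itemize}
\end{prop}

In Tables 1 and 2 we have $P_{-1}=1$ and $v=1/r_X$. The values of $m_0$
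are computed from \eqref{Q}. The remaining columns and the underlining
are used in Section 4.

{\small
$$\begin{array}{lcccc}
\multicolumn{5}{c}{\text{Table 1}}\\
B&r_X&(m_0,m_1,m_2)&m_0m_1v&m_0m_1m_2v\\ \hline
2,(2,5),(3,13)&130&(4,5,13)&2/13&2\\
(3,8),3^2,5&120&(3,5,16)&1/8&2\\
2,(2,5),(2,7),8&280&(7,8,10)&1/5&2\\
2,(2,5),4,(2,9)&180&(4,5,18)&1/9&2\\
2,(2,5),3,(2,11)&330&(5,6,22)&1/11&2\\
(2,5)^2,4,7&140&(5,7,8)&1/4&2\\
2^2,3^2,5,8&120&(6,8,10)&2/5&4\\
(3,7),3,4,8&168&(7,8,9)&1/3&3\\
2,(2,5),3,4,9&180&(8,9,10)&2/5&4
\end{array}$$

$$\begin{array}{lccc|lccc}
\multicolumn{8}{c}{\text{Table 2}}\\
B&r_X&m_0&\xi&B&r_X&m_0&\xi\\ \hline
2^3,(3,7),5&70&2&1/7&2^2,(3,11),6&66&4&1/7\\
(5,14),5&70&3&1/7&2,(3,8),(2,11)&88&5&1/7\\
2,3^2,(2,7),4&84&3&1/7&2,\underline{(3,8)},5,6&120&5&1/6\\
2,3,(3,10),4&60&3&1/7&2^2,3^2,6,7&42&6&1/7\\
2,3^2,(3,11)&66&3&1/7&(3,7),(2,7),\underline8&56&7&1/6\\
2,(4,13),4&52&3&1/7&2,(2,5),3,4,10&60&8&1/6\\
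2^2,3,4,5^2&60&4&1/7&2,(3,8),4,\underline9&72&8&1/6\\
2^2,(2,7),4,6&84&4&1/7&&&&
\end{array}$$

$$\begin{array}{clccccc}
\multicolumn{7}{c}{\text{Table 3}}\\
P_{-1}&B&v&m_0&\varrho&\xi&\delta_0\\ \hline
1&2^2,(4,9),5&1/45&2&180&1/7&1/42\\
1&(4,11),3,5&2/165&3&165&1/7&1/35\\
1&2^2,3,(2,9),5&1/45&4&540&1/7&1/28\\
1&(3,7),4^2,5&1/70&4&560&1/7&1/28\\
1&(3,7),4,(2,9)&5/252&4&252&1/7&1/28\\
1&(3,7),(3,13)&2/91&4&91&1/7&1/28\\
1&\underline{(3,7)},3,5,6&1/70&5&630&1/6&1/30\\
1&(3,7),3,(2,11)&4/231&5&231&1/7&1/21\\
1&2^2,3^2,5,9&1/45&6&540&1/6&1/24\\
1&2^2,3^2,(2,13)&1/39&6&468&2/13&2/39\\
1&(3,7),3,4,9&5/252&7&756&1/5&1/25\\
1&2,(2,5),(2,7),9&11/630&7&630&1/5&1/25\\
0&2^7,(3,7),5&1/70&6&140&1/7&1/14\\
0&2^6,(4,9),5&1/45&6&180&1/7&1/14\\
0&2^5,(5,11),5&3/110&6&220&1/7&1/14\\
0&2^9,3,7&1/42&6&84&1/7&1/14\\
0&2^5,3^2,\underline{(2,7)},4&1/84&8&504&1/5&1/20\\
0&2^5,3,(3,10),4&1/60&8&120&1/5&1/20\\
0&2^2,(2,5)^3,3,4&1/60&8&600&1/5&1/20\\
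0&2^5,3^2,(3,11)&1/66&8&396&2/11&2/33
\end{array}$$}

\begin{proof}
We use the initial basket $B^0$ of \cite[Section 2]{CC}. For
$(b,r)\in B$ write $b=p+q$ and $r=pn+q(n+1)$ with $p\geq1$, $q\geq0$.
Then $B^0$ is obtained by replacing each $(b,r)$ by $p$ copies of $n$
and $q$ copies of $n+1$. Let $n_j$ be the multiplicity of $j$ in $B^0$,
and put $\sigma=\sum n_j$. Call $pq/(n(n+1)r)$ the {\it gain} of
$(b,r)$. By \eqref{Q},
$$v=v_0+(\text{sum of the gains}),\qquad
v_0=2P_{-1}-6+\sum_jn_j\Big(1-\frac1j\Big).$$
A point made of both $2$'s and $3$'s has gain at least $\frac1{30}$.
Let $\epsilon$ be the sum of $\min\{p,q\}$ over these points. Formula
\eqref{Q} also gives
$$Q_k=2+k^2(P_{-1}-3)+\tbinom k2\sigma-\Delta_k,$$
where $\Delta_2=0$, $\Delta_3=n_2$, $\Delta_4=2n_2+n_3$, and
$$\Delta_5=4n_2+2n_3+n_4-\epsilon,\qquad
\Delta_6=6n_2+3n_3+2n_4+n_5.$$

{\bf Case 1.} $P_{-1}\geq2$.

If $P_{-1}\geq3$ or $\sigma\geq4$, then $v>0$ implies $v\geq\frac16$.
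Otherwise $\sigma=3$, and $v$ has one of the forms
$1-\frac1r-\frac1{r'}-\frac1{r''}$, $1-\frac4r-\frac1{r'}$ or
$1-\frac9r$. The least positive values are $\frac1{42}$, $\frac1{30}$
and $\frac1{10}$. So (a) holds.
\smallskip

{\bf Case 2.} $P_{-1}=0$.

If $P_{-2}=0$, then $B$ is one of the 23 baskets of
\cite[Theorem 3.5]{CC}. Four of them are the last four rows of Table 3.
One is $2^5,3,(2,7)^2$, with $v=\frac1{42}$, which satisfies (c). The
others have $m_0\leq6$ and $v\geq\frac1{30}$. If $P_{-2}>0$ and
$P_{-4}\geq2$, then $v\geq\frac1{30}$ by \cite[Section 4]{CC} (see also
\cite[Proposition 2.2]{JZ}), so (a) holds.

Let $P_{-2}=P_{-4}=1$. Then $\sigma=11$, $n_2=9-P_{-3}$ and
$n_3=1+3P_{-3}$. So $P_{-3}=0$ and $B^0=\{2^9,3,n\}$ with $n\geq4$. If
$n=4$ then $v<0$. Hence $n\geq5$, $B=\{2^{10-b},(b,2b+1),n\}$, and
\begin{equation}\label{chain}
v=\frac14-\frac1n-\frac1{4(2b+1)}.
\end{equation}
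Here $P_{-5}=\epsilon\leq1$ and $P_{-6}=2+\epsilon-n_5\geq2$, so
$m_0=6$. We have $0<v<\frac3{98}$ only for
$(n,b)=(5,3),(5,4),(5,5),(7,1)$.
\smallskip

{\bf Case 3.} $P_{-1}=1$ and $P_{-2}\geq2$, that is, $\sigma\geq7$.

If $\sigma=7$, then $Q_3\geq0$ gives $n_2\leq5$, and if equality holds
then $P_{-4}\geq3$ gives $n_3\leq1$. So one of the following holds:
$v_0\geq\frac1{20}$; or $B^0$ is $\{2^8\}$, $\{2^4,3^3\}$ or
$\{2^5,4^2\}$, where $v_0=0$ and hence $v\geq\frac1{30}$; or
$B^0=\{2^5,3,n\}$ with $n\geq4$. In the last case, as above, $n\geq5$,
$B=\{2^{6-b},(b,2b+1),n\}$, and \eqref{chain} holds. We have
$0<v<\frac1{42}$ only for $n=5$ and $b=3,4$.
\smallskip

{\bf Case 4.} $P_{-1}=P_{-2}=1$, that is, $\sigma=6$.

All $Q_k$ are non-negative. So $n_2\leq2$ and $2n_2+n_3\leq6$, and
$m_0\leq4$ unless $n_2=n_3=2$. Suppose $n_2=0$, or $n_2=1$ and
$n_3\leq2$, or $n_2=2$ and $n_3=0$. Then $v_0\geq\frac1{20}$, apart
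from $\{3^6\}$ and $\{2^2,4^4\}$, for which $v=0$. Five subcases
remain, in which $4\leq n\leq n'\leq n''$.

(1) $B^0=\{2,3^3,n,n'\}$. Here $v_0\geq\frac1{20}$ unless $n=n'=4$, in
which case $v_0=0$. Then $v<\frac1{42}$ only if exactly one point has
$b>1$, and it is $(2,7)$, $(3,10)$, $(3,11)$ or $(4,13)$.

(2) $B^0=\{2,3^4,n\}$. If $n=4$, then
$v\leq-\frac1{12}+\frac1{21}+\frac1{48}<0$. So $n\geq5$,
$B=\{(b,3b-1),3^{5-b},n\}$ and $v=\frac29-\frac1n-\frac1{9(3b-1)}$. We
have $0<v<\frac1{42}$ only for $n=5$ and $b=3,4,5$.

(3) $B^0=\{2^2,3,n,n',n''\}$. From $Q_6\geq0$ we get $n_4\leq2$. Then
$v_0<\frac1{42}$ only for the triples $(4,5,5)$, $(4,4,6)$, $(4,4,5)$,
where $v_0=\frac1{60},0,-\frac1{30}$. Assume $v<\frac1{42}$. For the
first triple, the only possible point with $b>1$ is $(2,9)$. For the
second, there is exactly one such point, $(2,7)$ or $(3,11)$. For the
third, $B$ is the union of $\{2,(2,5)\}$ or $\{(3,7)\}$ with one of
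$\{4^2,5\}$, $\{4,(2,9)\}$, $\{(3,13)\}$. The first of these six unions
has $v=0$.

(4) $B^0=\{2^2,3^2,n,n'\}$ with $n\geq5$. Then $Q_5=\epsilon$ and
$Q_6=2-n_5$. We have $B=B'\cup B''$ and $v=u'-u''$, where
{\small
$$\begin{array}{c|ccccc}
B'&2^2,3^2&2,(2,5),3&2,(3,8)&(3,7),3&(2,5)^2\\ \hline
u'&1/3&11/30&3/8&8/21&2/5
\end{array}$$
$$\begin{array}{c|ccccccccc}
B''&5^2&5,6&(2,11)&5,7&6^2&5,8&5,9&6,7&(2,13)\\ \hline
u''&2/5&11/30&4/11&12/35&1/3&13/40&14/45&13/42&4/13
\end{array}$$}%
and $u''\leq\frac3{10}$ for all other $B''$. For the first $B'$ we have
$m_0=6$, and $0<v<\frac3{98}$ selects the last four $B''$. For the
other $B'$ we have $m_0=5$, and $0<v<\frac1{42}$ gives
$v=\frac1{330},\frac1{120},\frac1{88},\frac1{70},\frac4{231}$.

(5) $B^0=\{2^2,3^2,4,n'\}$. From $Q_6\geq0$ we get $n'\geq6$ and
$Q_6=0$, and $Q_5=\epsilon-1$ gives $\epsilon\geq1$. So
$B=B'\cup\{n'\}$ and $v=u'-1/n'$, where
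{\small
$$\begin{array}{lc|lc|lc}
B'&u'&B'&u'&B'&u'\\ \hline
(2,5)^2,4&3/20&2,(3,8),4&1/8&(3,7),3,4&11/84\\
2,(2,5),3,4&7/60&2,(2,5),(2,7)&9/70&(3,7),(2,7)&1/7
\end{array}$$}%
By \eqref{24}, $n'\leq11$. For $u'=\frac3{20}$ we have $m_0=5$, and
$0<v<\frac1{42}$ only for $n'=7$. Otherwise $m_0\geq7$, and (c) holds
unless $n'=9,10$ for $u'=\frac7{60}$; $n'=9$ for $u'=\frac18$; $n'=8,9$
for $u'=\frac9{70}$ or $\frac{11}{84}$; or $n'=8$ for $u'=\frac17$.

The baskets singled out in Cases 2--4 are exactly those of the three
tables.
\end{proof}

\end{document}
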